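\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,booktabs}
\usepackage[colorlinks=true]{hyperref}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\SetKwProg{Procedure}{Procedure}{}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\OPT}{\mathrm{opt}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\har}{\mathrm{har}}
\newcommand{\A}{\mathcal{A}}

\title{One Half Is the Threshold for $O(1)$-Lipschitz Matching Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A matching algorithm is stable if a small change to its input causes only a proportionally small change to its output. We determine how well the maximum weight matching problem can be approximated when the constant of proportionality, the Lipschitz constant of Kumabe and Yoshida, may not depend on the graph. They achieved the ratio $1/8-\epsilon$, and no ratio below $1$ had been ruled out. We show that the threshold is exactly $1/2$.

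On the positive side, we give a polynomial-time $(1/2-\epsilon)$-approximation algorithm for general graphs whose Lipschitz constant depends only on $\epsilon$. On the negative side, we show that every $(1/2+\epsilon)$-approximation algorithm has unbounded sensitivity, even on unweighted bipartite graphs and regardless of its running time. Hence randomized greedy has the best ratio among all algorithms of constant sensitivity.

We also determine the type of growth needed to pass the threshold in unweighted graphs. For every small fixed $\epsilon$, the optimal sensitivity of a $(1/2+\epsilon)$-approximation on $n$ vertices lies between two iterated logarithms $\log\log\cdots\log n$, each with $\epsilon^{-\Theta(1)}$ iterations.
\end{abstract}

\tableofcontents

\section{Introduction}

Matchings are used to assign tasks, allocate resources, and pair up users, usually on the basis of data that is noisy or revised over time. Each reassignment has a cost, so a minor revision of the data should not rearrange much of the matching. Exact algorithms cannot promise this, because on a long even cycle one edge decides which of two disjoint matchings is optimal. Some loss in the objective is therefore necessary, and the basic question is how much.

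Kumabe and Yoshida~\cite{KY23} formalized this kind of stability as \emph{Lipschitz continuity}. For the minimum spanning tree problem, they showed that every ratio $1+\epsilon$ is compatible with a Lipschitz constant independent of the graph. For the maximum weight matching problem, they obtained such a constant at ratio $1/8-\epsilon$. Their lower bound left open whether matchings behave like spanning trees.

The question has remained open for unweighted graphs too. There, randomized greedy has ratio $1/2$ and constant sensitivity~\cite{CHK16,VY21}, and to our knowledge no larger constant ratio below $1$ has been either achieved or excluded. In this paper we answer both questions.

\subsection{Lipschitz Continuity and Sensitivity}

Let $G=(V,E)$ be a graph. For edge sets $M,M'$ and weight vectors $w,w'\in\mathbb{R}_{\ge0}^E$, put
\[
d_{\mathrm w}((M,w),(M',w'))=\sum_{e\in M\cap M'}|w(e)-w'(e)|+w(M\setminus M')+w'(M'\setminus M).
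\]

\begin{definition}[Lipschitz constant~\cite{KY23}]
A randomized algorithm $\A$ is \emph{$L$-Lipschitz on $G$} if, for all $w,w'\in\mathbb{R}_{\ge0}^E$, the outputs $M=\A(G,w)$ and $M'=\A(G,w')$ can be coupled so that
\[
\E d_{\mathrm w}((M,w),(M',w'))\le L\|w-w'\|_1 .
\]
It is $L$-Lipschitz \emph{under shared randomness} if this holds when both runs use the same internal randomness.
\end{definition}

\begin{definition}[Sensitivity~\cite{VY21,YZ21}]
A randomized algorithm $\A$ for unweighted graphs has (worst-case) \emph{sensitivity} at most $L$ on $G$ if, for every $e\in E$, its outputs on $G$ and $G-e$ can be coupled so that $\E|\A(G)\triangle\A(G-e)|\le L$. The version under shared randomness is defined as above.
\end{definition}

An \emph{$\alpha$-approximation algorithm} always outputs a matching, and its expected weight (or size) is at least $\alpha$ times the optimum. Our upper bounds hold under shared randomness, while our lower bounds allow arbitrary couplings.

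\subsection{The Approximation Threshold for Matching}

Table~\ref{tab:results} compares our bounds with earlier ones. We write $\log^{(j)}$ for the $j$-fold iterated logarithm.

\begin{table}[t]
\centering
\caption{Stability bounds for matching on graphs with $n$ vertices and maximum degree $\Delta$. The third column gives the Lipschitz constant for the weighted problem and the sensitivity for the unweighted one. The parameters $\epsilon$ and $P$ are fixed.}\label{tab:results}
\begin{tabular}{llll}
\toprule
Problem & Ratio & Stability & Reference\\
\midrule
Weighted & $1/8-\epsilon$ & $O(\epsilon^{-1})$ & \cite{KY23}\\
 & $\alpha$ & $\Omega(\alpha)$ & \cite{KY23}\\
 & $1/2-\epsilon$ & $\epsilon^{-O(1/\epsilon)}$ & Sec.~\ref{sec:weighted}\\
 & $1/2+\epsilon$ & at least $\log^{(O(\epsilon^{-3}))}n$ & Sec.~\ref{sec:lower}\\
\midrule
Unweighted & $1/2$ & $O(1)$ & \cite{CHK16,VY21}\\
 & $1-\epsilon$ & $\min\{\Delta^{O(1/\epsilon)},\sqrt n(\epsilon^{-1}\log n)^{O(1/\epsilon)}\}$ & \cite{YZ25}\\
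 & $1/2+\Omega(P^{-2})$ & $O_P(\log^{(P)}n)$ & Sec.~\ref{sec:unweighted}\\
 & $1/2+\epsilon$ & at least $\log^{(O(\epsilon^{-3}))}n$ & Sec.~\ref{sec:lower}\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}\label{thm:threshold}
Let $\epsilon\in(0,1/2)$.
\begin{enumerate}
\item[(i)] The maximum weight matching problem has a polynomial-time $(1/2-\epsilon)$-approximation algorithm that is $O_\epsilon(1)$-Lipschitz under shared randomness on every graph.
\item[(ii)] For no constant $L$ is there a $(1/2+\epsilon)$-approximation algorithm that is $L$-Lipschitz on all bipartite graphs. The same holds for sensitivity at most $L$ on unweighted bipartite graphs.
\end{enumerate}
\end{theorem}

The lower bound behind (ii) grows very slowly with $n$. Our second result shows that, for unweighted graphs, this is the true behavior. Let $s_\epsilon(n)$ be the infimum of all $L$ such that some $(1/2+\epsilon)$-approximation algorithm has sensitivity at most $L$ on every simple $n$-vertex graph.

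\begin{theorem}\label{thm:iterated}
There are absolute constants $c,C>0$ such that, for every sufficiently small $\epsilon>0$ and all $n\ge n_0(\epsilon)$,
\[
\log^{(\lceil C/\epsilon^3\rceil)}n\;\le\; s_\epsilon(n)\;\le\;\log^{(\lfloor c/\sqrt\epsilon\rfloor)}n .
\]
The upper bound is attained in polynomial time.
\end{theorem}

Theorem~\ref{thm:threshold} follows from Theorems~\ref{thm:weighted} and~\ref{thm:lower}. Theorem~\ref{thm:iterated} follows from Theorem~\ref{thm:lower} and from Theorem~\ref{thm:unweighted} with $P=\lfloor 1/(40\sqrt\epsilon)\rfloor$.

We do not determine the exact exponent of $\epsilon$ in the number of iterations. For weighted graphs, we also leave open the ratio exactly $1/2$, and whether the constant in Theorem~\ref{thm:threshold}(i) can be polynomial in $1/\epsilon$.

\subsection{Related Work}

\paragraph{Stability of matching.}
Yoshida and Zhou~\cite{YZ21} claimed a $(1-\epsilon)$-approximation with sensitivity $O_\epsilon(1)$. Yoshida and Zhang~\cite{YZ25} found a flaw in its analysis of randomized greedy under vertex deletions, and proved the bounds in Table~\ref{tab:results}. Theorem~\ref{thm:threshold}(ii) shows that the claim cannot be recovered by any algorithm. The earlier lower bounds that grow with $n$ concern exact algorithms~\cite{VY21} or deterministic ones~\cite{YZ21}. Pointwise Lipschitz constants, which may depend on the weights, are studied in~\cite{KY23,LVYZ24}.

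\paragraph{Sensitivity lower bounds.}
Polynomial lower bounds are known for approximating constraint satisfaction and covering problems, by way of probabilistically checkable proofs and locally testable codes~\cite{FY26,FHY26,YZ26}. Our proof uses neither.

\paragraph{Streaming and online matching.}
Assadi, Jiang, and Xiang~\cite{AJX1,AJX2} recently proved that $1/2$ is the optimal ratio for single-pass semi-streaming matching. The combinatorial skeleton of our hard instance is their random-walk ``blueprint''~\cite{AJX2}: vertices carry randomly delayed gambler's ruin walks, and ruined walks are paired according to their maxima. We prove the variant that we need. Their bound does not apply to our algorithms, which see the entire graph and have unlimited memory. What we add is a realization of the skeleton that varies gradually with its hidden parameters, and an isoperimetric argument that replaces the memory bound.

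In the other direction, Lee and Singla~\cite{LS17} showed that $1/2$ can be beaten online when the edges arrive in a constant number of batches. The same phenomenon underlies Section~\ref{sec:unweighted}.

\subsection{Technical Overview}

\paragraph{Maximum weight matching.}
The local ratio algorithm~\cite{BBFR04,PS17} assigns a \emph{gain} to each edge in a forward pass, and builds a $1/2$-approximate matching in a backward pass. Gamlath et al.~\cite{GKMS19} ran it in random order to save space. We prove that in random order the vector of gains is $2$-Lipschitz in $\ell_1$. The proof uses a supermartingale in the spirit of the analysis of the Pivot algorithm by Dalirrooyfard, Makarychev, and Mitrovi\'c~\cite{DMM24}.

The backward pass is not stable, so we alter it in two ways. An edge takes part with probability proportional to its gain (capped at one), and a few random edges occupy their endpoints even when they are rejected. The latter stops long chains of changes. Widely varying weights are handled by leaving gaps between weight classes, as Gupta and Peng~\cite{GP13} do.

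\paragraph{Maximum matching.}
We build a bounded-degree multigraph from greedy matchings, admitting an edge only while its endpoints have a small degree sum. Rules of this type come from edge-degree constrained subgraphs~\cite{BS15,Ber20}. Epoch $j$ uses samples of rate $1/\log^{(j)}n$. An edge that is first sampled in epoch $j$ causes $O(\log^{(j)}n)$ changes, because the earlier epochs have already thinned out the graph. These two factors cancel in every epoch but the last. Since there are few epochs, most edges at a saturated vertex are inserted strictly below the degree threshold, and this slack yields the advantage over $1/2$.

\paragraph{Lower bounds.}
Our instance has $P$ stages of edges and hidden vectors $z_1,\dots,z_P$ in hypercubes. The edges of stage $p$ depend only on $z_1,\dots,z_{p-1}$. To beat $1/2$, an algorithm must, for some $p$, output many stage-$p$ edges that are \emph{split} by $z_p$. For each fixed edge, being split is a rare event.

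Each stage is far sparser than the one before it. Consequently, flipping a small fraction of the coordinates of $z_p$ changes few edges, and a stable algorithm barely reacts. By small-set expansion, the same noise destroys any strong correlation with a rare event. Hence a stable algorithm outputs few split edges, even if it can compute $z_p$ from its input.

\subsection{Preliminaries}

We write $[P]=\{1,\dots,P\}$, $\nu(G)$ for the maximum size of a matching, and $\OPT(w)$ for the maximum weight of a matching. Let $\log^{(0)}x=x$ and $\log^{(j+1)}x=\max\{1,\log_2\log^{(j)}x\}$. Let $\exp^{(j)}$ be the $j$-fold iterate of $x\mapsto2^x$. Graphs have no loops. Input graphs may have parallel edges in Section~\ref{sec:weighted} and are simple elsewhere. As in~\cite{KY23}, algorithms may sample and compute with real numbers.

We use the following two classical results.

\begin{theorem}[Edmonds~\cite{Edm65}]\label{thm:edmonds}
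Let $x\in\mathbb{R}_{\ge0}^E$ have total value at most $1$ at every vertex, and at most $(|S|-1)/2$ inside every vertex set $S$ of odd size. Then $x$ is a convex combination of matchings. For bipartite graphs, the first condition suffices.
\end{theorem}

\begin{theorem}[Small-set expansion; see {\cite[Section~9.5]{OD14}}]\label{thm:sse}
Let $z$ be uniform in $\{\pm1\}^d$, and obtain $z'$ by flipping each coordinate independently with probability $\gamma\in(0,1/2]$. Then every $S\subseteq\{\pm1\}^d$ satisfies $\Pr[z\in S,\ z'\in S]\le\Pr[z\in S]^{1/(1-\gamma)}$.
\end{theorem}

\section{Maximum Weight Matching}\label{sec:weighted}

This section establishes the positive half of Theorem~\ref{thm:threshold}.

\begin{theorem}\label{thm:weighted}
For every $\epsilon\in(0,1/2)$, the maximum weight matching problem has a polynomial-time $(1/2-\epsilon)$-approximation algorithm that is $\epsilon^{-O(1/\epsilon)}$-Lipschitz under shared randomness.
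\end{theorem}

\subsection{Algorithm Description}

Fix an integer $k\ge4$, and let $\Lambda=k^{k-1}$ and $\kappa=1/(k^2\Lambda)$. Algorithm~\ref{alg:weighted} uses the following independent random choices:
\begin{itemize}
\itemsep=0pt
\item a uniformly random order $\pi$ of $E$;
\item a uniform threshold $\theta(e)\in[0,1]$ for each edge $e$;
\item a \emph{mark} on each edge, present with probability $\kappa$;
\item a uniform shift $\zeta\in[0,k)$.
\end{itemize}
For $j\in\mathbb{Z}$, let $a_j=k^{jk+\zeta}$. \emph{Class $j$} consists of the edges with $w(e)\in[a_j,\Lambda a_j)$. Let $w_j$ agree with $w$ on class $j$ and be zero elsewhere. Some edges lie in no class.

\begin{algorithm}[t]
\caption{Stable local ratio algorithm}\label{alg:weighted}
\Procedure{\textnormal{\textsc{Bounded}$(G,w,a)$}}{
$\phi(v)\gets0$ for all $v\in V$\;
\For{$e=uv\in E$ in the order $\pi$}{
$g(e)\gets\max\{0,w(e)-\phi(u)-\phi(v)\}$\;
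Add $g(e)$ to both $\phi(u)$ and $\phi(v)$\;}
$S\gets\{e: g(e)>a\theta(e)/k\}$\;
$M\gets\emptyset$, and declare all vertices free\;
\For{$e\in S$ in the reverse of $\pi$}{
\lIf{both endpoints of $e$ are free}{add $e$ to $M$}
\lIf{$e\in M$ or $e$ is marked}{declare both endpoints of $e$ occupied}}
\Return $M$\;}
\Procedure{\textnormal{\textsc{LipMatch}$(G,w)$}}{
$M_j\gets\textsc{Bounded}(G,w_j,a_j)$ for each nonempty class $j$ (and $M_j=\emptyset$ otherwise)\;
\Return $\bigcup_i\{e\in M_i: e\text{ shares no endpoint with an edge of }\bigcup_{j>i}M_j\}$\;}
\end{algorithm}

We call $g(e)$ the \emph{gain} of $e$. An edge of class $j$ meets at most two edges of each $M_i$ with $i<j$. The total weight of all these edges is at most
\begin{equation}\label{eq:kill}
2\sum_{i<j}\Lambda a_i=\frac{2a_j}{k(1-k^{-k})}\le\frac{4a_j}{k}.
\end{equation}

\subsection{Approximation Ratio}

\begin{lemma}\label{lem:bounded-approx}
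Suppose that all nonzero weights lie in $[a,\Lambda a]$. Then $M=\textsc{Bounded}(G,w,a)$ satisfies $\E w(M)\ge(1-2/k)\OPT(w)/2$.
\end{lemma}
\begin{proof}
Fix $\pi$. After the forward pass, $\phi(u)+\phi(v)\ge w(uv)$ for every edge. Hence $\OPT(w)\le\sum_v\phi(v)=2g(E)$.

If $g(e)>0$, then $w(e)$ is at least $g(e)$ plus the total gain of the edges that precede $e$ in $\pi$ and meet $e$. Call $f\in E$ \emph{available} if both its endpoints are free when the backward pass reaches its position. An unavailable edge meets a later edge of $S$ that is in $M$ or marked, and an available edge of $S$ is in $M$. Therefore
\[
g(E)\le w(M)+\sum_{e\in S\text{ marked}}w(e)+\sum_{f\notin S\text{ available}}g(f).
\]

Let $p_e=\Pr[e\in S]=\min\{1,kg(e)/a\}$. The first sum has expectation $\kappa\sum_ep_ew(e)\le\kappa k\Lambda g(E)=g(E)/k$. For the second sum, note that $(1-p_f)g(f)\le p_fw(f)/k$, and that the availability of $f$ is independent of $\theta(f)$. Its expectation is thus at most
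\[
\frac1k\sum_f\Pr[f\text{ is available}]\,p_f\,w(f)=\frac1k\E w(M).
\]
We obtain $(1+1/k)\E w(M)\ge(1-1/k)g(E)$, which implies the lemma.
\end{proof}

\begin{lemma}\label{lem:weighted-approx}
\textsc{LipMatch} has approximation ratio at least $1/2-4/k$.
\end{lemma}
\begin{proof}
An edge of positive weight lies in some class with probability $1-1/k$, so $\E\sum_j\OPT(w_j)\ge(1-1/k)\OPT(w)$. By~\eqref{eq:kill}, the output has weight at least $(1-4/k)\sum_jw(M_j)$. By Lemma~\ref{lem:bounded-approx}, the ratio is at least $\frac12(1-\frac1k)(1-\frac2k)(1-\frac4k)\ge\frac12-\frac4k$.
\end{proof}

\subsection{Lipschitz Continuity}

The main step concerns the forward pass, and it holds for arbitrary weights.

\begin{lemma}\label{lem:gains}
Let $g$ and $g'$ be the gain vectors for $w$ and $w'$ under the same uniformly random order $\pi$. Then $\E\|g-g'\|_1\le2\|w-w'\|_1$.
\end{lemma}
\begin{proof}
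At any time in the forward pass, the \emph{slack} of an edge $f=xy$ is $w(f)-\phi(x)-\phi(y)$. Slacks never increase, and processed edges have nonpositive slack.

For each $\pi$, the map $w\mapsto g$ is continuous and piecewise linear. The slack of $f$ at its turn is $w(f)$ minus one of finitely many linear forms in the other weights. Thus, outside a finite union of hyperplanes, the set of edges with positive gain is locally constant for every $\pi$. We show that $\E\|\partial g/\partial w(e)\|_1\le2$ for every such $w$ and every edge $e=uv$. Integrating along the segment from $w$ to $w'$ then proves the lemma for such $w$, and continuity gives the general case.

\emph{Tokens.} Write $\partial$ for $\partial/\partial w(e)$. If $g(e)=0$, then $\partial g=0$. Otherwise $\partial g(e)=1$, and just after $e$ is processed, $\partial\phi$ equals $1$ at $u$ and $v$ and $0$ elsewhere. A later edge $f=xy$ of positive gain has $\partial g(f)=-\partial\phi(x)-\partial\phi(y)$. It replaces $(\partial\phi(x),\partial\phi(y))$ with $(-\partial\phi(y),-\partial\phi(x))$.

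So $\partial\phi$ is the sum of two tokens of value $\pm1$, which start at $u$ and $v$. A token crosses every edge of positive gain that is processed at its current vertex. We count its creation as a crossing of $e$. Then $\|\partial g\|_1$ is at most the total number of crossings. By symmetry, it suffices to show that the token starting at $u$ makes at most one crossing in expectation.

\emph{A supermartingale.} Reveal $\pi$ one edge at a time. Let $N$ be the number of crossings so far, and let $D$ be the set of edges that the token would cross if they came next. Before the token exists, $D=\{e\}$ if $e$ has positive slack, and $D=\emptyset$ otherwise. Afterwards, $D$ consists of the edges of positive slack at the token's vertex. For $f\in D$, consider the vertex to which $f$ would bring the token, and let $K(f)$ be the set of edges at that vertex whose slack exceeds that of $f$. All edges of $D$ and $K(f)$ are unprocessed.

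We claim that if the next edge is $h$, then $N+|D|$ increases by at most
\begin{equation}\label{eq:drift}
\mathbf 1[h\in D]\cdot|K(h)|-|\{f\in D:h\in K(f)\}|.
\end{equation}
If $h\notin D$, no crossing occurs and no edge enters $D$. Every $f\in D$ with $h\in K(f)$ gets negative slack and leaves $D$. If $h\in D$, the new set $D$ is contained in $K(h)$, so the increase is at most $1+|K(h)|-|D|$. This is at most~\eqref{eq:drift}, because $h\notin K(h)$.

The sum of~\eqref{eq:drift} over all unprocessed edges $h$ is zero. Hence $N+|D|$ is a supermartingale. Its initial value is at most $1$, so the final value of $N$ has expectation at most $1$.
\end{proof}

\begin{lemma}\label{lem:bounded-lip}
Suppose that all nonzero entries of $w$ and $w'$ lie in $[a,\Lambda a]$. Let $M$ and $M'$ be the corresponding outputs of \textsc{Bounded} under shared randomness. Then $\E|M\triangle M'|\le6k^3\Lambda\|w-w'\|_1/a$.
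\end{lemma}
\begin{proof}
By Lemma~\ref{lem:gains}, the sets $S,S'$ of the two runs satisfy $\E|S\triangle S'|\le(k/a)\E\|g-g'\|_1\le(2k/a)\|w-w'\|_1$. These sets are independent of the marks. It therefore suffices to show that adding one edge $e$ to a fixed set $S$ changes at most $1+2/\kappa\le3k^2\Lambda$ output edges, in expectation over the marks.

The two backward passes agree until they reach $e$. Just after that, their outputs differ at most in $e$, and their sets of free vertices differ in at most two vertices. By the triangle inequality, it remains to consider two continuations whose free sets differ in a single vertex $y$, and to show that they differ in at most $1/\kappa$ edges in expectation.

An edge is added in exactly one of the continuations only if it joins $y$ to a free vertex $x$. If this edge is marked, both runs occupy $x$ and $y$ and agree from then on. Otherwise the free sets now differ exactly in $x$. Any other edge preserves the difference or erases it. Each disagreement is thus the last one with conditional probability at least $\kappa$, as required.
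\end{proof}

\begin{lemma}\label{lem:weighted-lip}
\textsc{LipMatch} is $(1+36k^3\Lambda^2)$-Lipschitz under shared randomness.
\end{lemma}
\begin{proof}
Let $M$ and $M'$ be the outputs for $w$ and $w'$. Consider $e\in M\setminus M'$, say with $e\in M_i$. Either $e\notin M'_i$, or $e$ meets an edge $f\in M'_j$ with $j>i$. In the latter case $f\notin M_j$, since $e\in M$. By~\eqref{eq:kill}, $w(M\setminus M')\le\sum_j\Lambda a_j|M_j\triangle M'_j|$. The same bound holds for $w'(M'\setminus M)$. Applying Lemma~\ref{lem:bounded-lip} for each fixed $\zeta$ gives
\[
\E d_{\mathrm w}((M,w),(M',w'))\le\|w-w'\|_1+12k^3\Lambda^2\,\E_\zeta\sum_j\|w_j-w'_j\|_1 .
\]

We finish by showing that an edge whose two weights are $x\le x'$ contributes at most $3(x'-x)$ to the last expectation. Its contribution is never more than $x+x'$, which suffices if $x'\ge2x$. Otherwise, an endpoint of a class interval separates $x$ from $x'$ with probability at most $(2/k)\log_k(x'/x)\le(x'-x)/(2x)$. The contribution is at most $3x$ in that event, and at most $x'-x$ outside it.
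\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Take $k=\lceil4/\epsilon\rceil$ in Lemmas~\ref{lem:weighted-approx} and~\ref{lem:weighted-lip}. The running time is polynomial because at most $|E|$ classes are nonempty.
\end{proof}

\section{Sensitivity of Maximum Matching}\label{sec:unweighted}

We now show that, in unweighted graphs, any fixed iterate of the logarithm is enough sensitivity to beat $1/2$.

\begin{theorem}\label{thm:unweighted}
For every fixed integer $P\ge1$, the maximum matching problem has a polynomial-time $\bigl(\frac12+\frac1{1600P^2}\bigr)$-approximation algorithm whose sensitivity under shared randomness is $O_P(\log^{(P)}n)$.
\end{theorem}

\subsection{Algorithm Description}

Let $\beta=10P$ and $\ell_j=\log^{(j)}n$. Let $\tau_j=1/\ell_j$ for $1\le j<P$, and let $\tau_P=1$. Algorithm~\ref{alg:unweighted} builds a multigraph $H$ in $P$ \emph{epochs}. Each epoch has $\beta$ \emph{low rounds} followed by two \emph{high rounds}. We write $d(v)$ for the current degree of $v$ in $H$, counted with multiplicity. An edge $uv$ of $G$ is \emph{open} if
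\[
d(u)+d(v)\le\beta\qquad\text{and}\qquad\max\{d(u),d(v)\}<\beta .
\]
Only open edges are inserted, so $H$ has maximum degree at most $\beta$. An edge that ceases to be open never becomes open again. In every round, each pair of vertices has its own independent sampling coin and uniform rank in $[0,1]$.

\begin{algorithm}[t]
\caption{Matching algorithm with iterated-logarithmic sensitivity}\label{alg:unweighted}
\Procedure{\textnormal{\textsc{EpochMatch}$(G)$}}{
$H\gets\emptyset$\;
\For{$j=1,\dots,P$}{
\For{$i=1,\dots,\beta+2$}{
\lIf{$i\le\beta$}{call the open edges $uv$ with $d(u)+d(v)\le\beta-2$ eligible}
\lElse{call all open edges eligible}
Let $F$ contain each eligible edge independently with probability $\tau_j$\;
Add to $H$ the greedy maximal matching of $F$, taken in order of rank\;}}
\Return the output of Lemma~\ref{lem:local}, with $\eta=1/(16\beta^2)$, on the simple graph underlying $H$\;}
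\end{algorithm}

The last line uses a standard consequence of local matching algorithms (cf.~\cite{NO08}). A proof is included in Appendix~\ref{app:missing}.

\begin{lemma}\label{lem:local}
For fixed $\beta$ and $\eta\in(0,1)$, there is a polynomial-time $(1-\eta)$-approximation algorithm for graphs of maximum degree at most $\beta$ with the following property. Under shared randomness, its outputs on any two such graphs $H,H'$ differ in $O_{\beta,\eta}(|H\triangle H'|)$ edges.
\end{lemma}

An edge is \emph{idle} in a round if it is eligible and the matching of that round covers neither of its endpoints.

\begin{lemma}\label{lem:idle}
An edge that is open at the end of an epoch was idle in some round of that epoch. In particular, no edge is open after epoch $P$.
\end{lemma}
\begin{proof}
Suppose that $uv$ stays open and is never idle. Then $d(u)+d(v)$ increases in every round in which $uv$ is eligible. It is therefore at least $\beta-1$ after the low rounds and at least $\beta+1$ after the high rounds, a contradiction. Since $\tau_P=1$, no edge is idle in epoch $P$.
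\end{proof}

\subsection{Approximation Ratio}

In this subsection, $H$ is the final multigraph, $d$ is its degree function, and $m$ is its number of edges.

\begin{lemma}\label{lem:many-edges}
We always have $m/\beta\ge\bigl(\frac12+\frac1{8\beta^2}\bigr)\nu(G)$.
\end{lemma}
\begin{proof}
Let $h(v)\le\min\{d(v),2P\}$ be the number of edges at $v$ inserted in high rounds. Inserting an edge between vertices of degrees $a$ and $b$ increases the sum of squared degrees by $2(a+b+1)$. This is at most $2(\beta-1)$ in a low round and at most $2(\beta+1)$ in a high round. Hence the numbers
\[
q(v)=d(v)(\beta-1-d(v))+2h(v)
\]
have a nonnegative sum. Put $y(v)=d(v)-q(v)/(2\beta^2)$, so that $\sum_vy(v)\le2m$. We have $y(v)\ge0$, because $q(v)\le(\beta+1)d(v)$.

By Lemma~\ref{lem:idle}, every edge $uv$ of $G$ falls into one of two cases.
\begin{itemize}
\itemsep=0pt
\item $d(u)+d(v)\ge\beta+1$. Since $q\le\beta^2/4+4P\le\beta^2/2$ everywhere, $y(u)+y(v)\ge\beta+1/2$.
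\item An endpoint, say $u$, has degree $\beta$. Then $q(u)\le-\beta+4P\le-\beta/2$, so $y(u)\ge\beta+1/(4\beta)$.
\end{itemize}
Summing over a maximum matching of $G$ gives $2m\ge(\beta+1/(4\beta))\nu(G)$.
\end{proof}

\begin{lemma}\label{lem:odd-sets}
We always have $\nu(H)\ge m/\beta$.
\end{lemma}
\begin{proof}
For $S\subseteq V$, let $d_S$ be the degree function of $H[S]$, and let $\df(S)=\sum_{v\in S}(\beta-d_S(v))$. Give each copy of an edge the value $1/\beta$. By Theorem~\ref{thm:edmonds}, it suffices to prove that $\df(S)\ge\beta$ whenever $|S|\ge3$.

Order the edges of $H[S]$ by insertion time. Just after an edge is inserted, the degrees of its endpoints in $H[S]$ sum to at most $\beta+2$. Applying this to the last edge, if there is one, shows that
\begin{equation}\label{eq:def}
\df(S)\ge\beta-2\qquad\text{for every nonempty }S.
\end{equation}

Suppose that $|S|\ge3$ and $\df(S)<\beta$. As $\beta$ and $\df(S)$ are even, $\df(S)=\beta-2$. Let $uv$ be the last edge of $H[S]$, and let $T=S\setminus\{u,v\}$. The vertices $u$ and $v$ already contribute at least $\beta-2$ to $\df(S)$, so $d_S=\beta$ on $T$.

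Let $a_u$ and $a_v$ be the numbers of edges joining $u$ and $v$ to $T$. Consider the last edge of $H[S]$ that meets $T$. Just after its insertion, every vertex of $T$ has degree $\beta$ in $H[S]$, so one endpoint of this edge has degree at most $2$. That endpoint lies outside $T$, and we may assume it is $v$. Thus $a_v\le2$.

Now $\df(T\cup\{u\})=\beta-a_u+a_v$, so~\eqref{eq:def} gives $a_u\le4$. But then $\df(T)=a_u+a_v\le6<\beta-2$, contradicting~\eqref{eq:def}.
\end{proof}

\subsection{Sensitivity}

We first bound the effect of a vertex deletion on randomized greedy. The bound depends only on the degree of the deleted vertex.

\begin{lemma}\label{lem:greedy}
Let $v$ be a vertex of degree $r$ in a simple graph $F$. Run greedy on $F$ and on $F-v$ with the same uniformly random edge order. The two matchings differ in a possibly empty path starting at $v$, whose expected length is at most $1+\ln(1+r)$. Every vertex other than the ends of this path is matched in both runs or in neither.
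\end{lemma}
\begin{proof}
In the run on $F-v$, regard $v$ as matched from the start. At all times, exactly one vertex $y$ is unmatched in one run and matched in the other. Initially $y=v$. Call a vertex \emph{free} if it is unmatched in both runs. The runs treat an edge differently exactly when it joins $y$ to a free vertex $x$. In that case $y$ becomes matched in both runs, and $x$ takes over its role. This proves the structural claims.

Let $N$ be the current length of the path, let $D$ be the set of edges from $y$ to free vertices, and let $R=|D|$. For $f=yx\in D$, let $K(f)$ be the set of edges from $x$ to free vertices. The sets $K(f)$ are disjoint from $D$, and all these edges are unprocessed. Put $\har(R)=\sum_{i=1}^R1/i$, and consider $\Psi=N+\har(R)$.

If $R=0$, then $\Psi$ never changes again. Otherwise let $h$ be the next edge.
\begin{itemize}
\itemsep=0pt
\item If $h\in D$, then $\Psi$ increases by $1+\har(|K(h)|)-\har(R)$. By concavity, this is at most $|K(h)|/R$.
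\item If $h\notin D$, every $f$ with $h\in K(f)$ leaves $D$. So $\Psi$ decreases by at least $|\{f\in D:h\in K(f)\}|/R$.
\end{itemize}
Summing over $h$ shows that $\Psi$ is a supermartingale. Hence $\E N\le\har(r)\le1+\ln(1+r)$.
\end{proof}

Fix an edge $e$ of $G$. Let $\Gamma_j$ be the graph of open edges at the start of epoch $j$ in the run on $G-e$. For an integer $r\ge1$, let $B_j(r)$ be the set of vertices within distance $r$ of an endpoint of $e$ in $\Gamma_j$. Define
\[
D_j(r)=2+\max_{v\in B_j(r)}\deg_{\Gamma_j}(v),\qquad Z_j=\sum_{r\ge1}\frac{D_j(r)}{r^4}.
\]
Then $|B_j(r)|\le D_j(r)^{r+1}$ and $D_j(r)\le r^4Z_j$.

\begin{lemma}\label{lem:degrees}
For every $j\in[P]$, we have $\E\ln Z_j=O_P(\ell_j)$.
\end{lemma}
\begin{proof}
We prove by induction on $j$ that $\E D_j(r)=O_P(r^2\ell_{j-1}^2)$ for all $r$. This gives $\E Z_j=O_P(\ell_{j-1}^2)$, and Jensen's inequality completes the proof. The case $j=1$ holds because $\ell_0=n$.

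Consider a round of an epoch $j<P$ and a vertex $v$. Scan the eligible edges in order of rank, revealing each coin when its edge is reached. Call an edge at $v$ a \emph{trial} if both its endpoints are unmatched at that moment. Each trial matches $v$ with probability $\tau_j$. Idle edges at $v$ are trials, and they exist only if all trials fail. Hence, given the past, $v$ has at least $x$ idle edges with probability at most $\exp(-\tau_jx)$.

Let $X$ be the largest number of idle edges at a vertex of $B_j(r)$ in a round of epoch $j$. Condition on the history before epoch $j$. A union bound and integration of the tail show that the conditional expectation of $X$ is at most
\[
\ell_j\bigl(1+\ln((\beta+2)|B_j(r)|)\bigr)=O_P\bigl(\ell_j\,r\ln D_j(r)\bigr).
\]
Since $B_{j+1}(r)\subseteq B_j(r)$, Lemma~\ref{lem:idle} gives $D_{j+1}(r)\le2+(\beta+2)X$. By Jensen's inequality and the induction hypothesis, $\E\ln D_j(r)=O_P(r\ell_j)$. Therefore $\E D_{j+1}(r)=O_P(r^2\ell_j^2)$.
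\end{proof}

\begin{lemma}\label{lem:H-sens}
Let $H$ and $H'$ be the multigraphs built for $G$ and $G-e$ under shared randomness. Then $\E|H\triangle H'|=O_P(\ell_P)$, where edges are counted with multiplicity.
\end{lemma}
\begin{proof}
Let $J\le P$ be the first epoch in which a sampling coin of $e$ succeeds. Then $\Pr[J=j]\le(\beta+2)\tau_j$, and $J$ is independent of all ranks and of the run on $G-e$.

Condition on $J=j$. The two runs coincide before epoch $j$, and afterwards they use only edges of $\Gamma_j+e$. We maintain a vertex set $W$, containing the endpoints of $e$, and an integer $s\ge1$ such that
\[
\text{the degrees in $H$ and $H'$ agree outside $W$},\qquad W\subseteq B_j(s),\qquad|H\triangle H'|\le s .
\]
At the start of epoch $j$, let $W$ consist of the endpoints of $e$, and let $s=1$.

In each subsequent round, the sampled graphs $F$ and $F'$ satisfy $F-W=F'-W$. Delete the vertices of $W$ one at a time from $F$, and likewise from $F'$. Lemma~\ref{lem:greedy} yields $2|W|$ paths in $\Gamma_j+e$, each starting in $W$. They cover the difference between the greedy matchings of $F$ and $F'$, and only their ends can be matched in just one of these matchings. Add the ends of the paths to $W$ and their lengths to $s$. This preserves the invariants and at most triples $|W|$, so $|W|=O_P(1)$ throughout.

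Given the past and the coins of the round, each of these paths has expected length at most
\[
1+\ln D_j(s)\le1+4s+\ln Z_j .
\]
So the conditional expectation of the new value of $s$ is $O_P(s+\ln Z_j)$. There are $O_P(1)$ rounds. By Lemma~\ref{lem:degrees}, the final value satisfies $\E[s\mid J=j]=O_P(\ell_j)$. Hence
\[
\E|H\triangle H'|\le\sum_{j=1}^PO_P(\tau_j\ell_j)=O_P(\ell_P).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unweighted}]
By Lemmas~\ref{lem:local}, \ref{lem:many-edges}, and~\ref{lem:odd-sets}, the ratio is at least $(1-\eta)(\frac12+\frac1{8\beta^2})\ge\frac12+\frac1{16\beta^2}$. Lemmas~\ref{lem:local} and~\ref{lem:H-sens} give the sensitivity bound.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

It remains to prove the negative results. The following theorem makes no assumption on running time.

\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ such that, for every $\epsilon\in(0,1/2]$ and $L\ge1$, some bipartite graph $G^*$ with at most $\exp^{(\lceil C/\epsilon^3\rceil)}(L)$ vertices has the following properties.
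\begin{enumerate}
\item[(i)] No $(1/2+\epsilon)$-approximation algorithm for the maximum matching problem has sensitivity at most $L$ on all spanning subgraphs of $G^*$.
\item[(ii)] No $(1/2+\epsilon)$-approximation algorithm for the maximum weight matching problem is $L$-Lipschitz on $G^*$, even for $\{0,1\}$-valued weights.
\end{enumerate}
\end{theorem}

Adding isolated vertices gives the lower bound $\log^{(\lceil C/\epsilon^3\rceil)}n$ for all large $n$. The theorem also shows that an algorithm of constant sensitivity has ratio at most $1/2+O((\log^*n)^{-1/3})$ on $n$-vertex graphs.

Throughout this section, let
\[
k=\lceil16/\epsilon\rceil,\qquad K=3k-2,\qquad P=k^3 .
\]

\subsection{Hypercubes and Random Walks}

\begin{lemma}\label{lem:majority}
Let $d$ be odd, let $x,x'\in\{\pm1\}^d$ have Hamming distance $r$, and let $z$ be uniform in $\{\pm1\}^d$. Then $\Pr[\sgn\langle x,z\rangle\ne\sgn\langle x',z\rangle]\le\sqrt{2r/d}$.
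\end{lemma}
\begin{proof}
We may assume $r\le d/2$. Write $\langle x,z\rangle=X+Y$ and $\langle x',z\rangle=X-Y$, where $X$ and $Y$ are independent sums of $d-r$ and $r$ uniform signs. The two signs differ exactly when $|X|<|Y|$. Since $X$ and $Y$ have opposite parities, this leaves at most $|Y|$ values for $X$. Each has probability at most $1/\sqrt{d-r}$. Finally, $\E|Y|\le\sqrt r$.
\end{proof}

The next lemma says that a function that is stable under noise cannot concentrate on a rare event.

\begin{lemma}\label{lem:hiding}
Let $z,z',\gamma$ be as in Theorem~\ref{thm:sse}, and let $\lambda=2^{-1/\gamma}$. If $\Pr[z\in A]\le\lambda^2$, then every $f\colon\{\pm1\}^d\to\mathbb{R}_{\ge0}$ satisfies
\[
\E\bigl[f(z)\mathbf 1[z\in A]\bigr]\le\lambda\E f(z)+2\E|f(z)-f(z')| .
\]
\end{lemma}
\begin{proof}
Each of the three expectations is the integral, over $\theta\ge0$, of the same expectation for the function $\mathbf 1[f>\theta]$. So let $f$ be the indicator of a set $S$ of measure $\sigma$. If $\sigma\ge\lambda$, the left side is at most $\lambda^2\le\lambda\sigma$. If $\sigma<\lambda$, Theorem~\ref{thm:sse} gives $\Pr[z\in S,\ z'\in S]\le\sigma^{1+\gamma}\le\sigma/2$. The left side is then at most $\sigma\le2\Pr[z\in S,\ z'\notin S]$.
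\end{proof}

Consider the simple random walk that starts at $k$ and stops on reaching $0$ or $K$. A \emph{ruin sequence} $\omega$ is a finite sequence of $\pm1$ steps along which this walk stops at $0$ on the last step. It has probability $2^{-|\omega|}$, and its \emph{peak} is the largest position that it visits. Put $a=k/K\in[\frac13,\frac13+\frac1k]$.

We use the standard gambler's ruin formulas. The ruin sequences have total probability $1-a$. For integers $k\le m\le K$, those with peak at least $m$ have total probability $\frac km(1-\frac mK)=\frac km-a$. The expected duration of the walk is $k(K-k)$, so
\begin{equation}\label{eq:duration}
\sum_\omega2^{-|\omega|}|\omega|\le2k^2 .
\end{equation}
The following pairing is a variant of the one in~\cite{AJX2}, with a fixed starting point.

\begin{lemma}\label{lem:pairing}
There is a nonnegative measure $\mu$ on pairs of ruin sequences such that both marginals are $\omega\mapsto2^{-|\omega|}$, and the peaks of every pair in its support sum to at least $K$.
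\end{lemma}
\begin{proof}
Lay out the ruin sequences as intervals of length $2^{-|\omega|}$ in $(a,1)$, in decreasing order of peak. Almost every $t\in(a,1)$ then belongs to a sequence of peak $\lfloor k/t\rfloor$. Pair $t$ with $t'=1+a-t$, and let $\mu$ be the resulting image of Lebesgue measure. By convexity,
\[
\frac kt+\frac k{t'}\ge\frac{4k}{1+a}=\frac{4k(3k-2)}{4k-2}\ge3k-1=K+1 .
\]
Thus the integer $\lfloor k/t\rfloor+\lfloor k/t'\rfloor$ exceeds $K-1$.
\end{proof}

\subsection{Construction}

\paragraph{Parameters.}
Let $\Delta_P=1$. For $p=P,P-1,\dots,1$, define
\begin{equation}\label{eq:params}
\begin{aligned}
\gamma_p&=(8kLP^2\Delta_p)^{-2},\qquad\qquad\lambda_p=2^{-1/\gamma_p},\\
d_p&=\text{the least odd positive integer with }2Pd_p^{-1/8}\le\lambda_p^2,\\
\Delta_{p-1}&=\Delta_p+P\,2^{P+Pd_p}.
\end{aligned}
\end{equation}
Note that $\lambda_p\le\gamma_p\le1/(kP)$.

\paragraph{The graph $G^*$.}
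A \emph{label} is a triple $(t,c,x)$, where $t\in[P]$, $c\in\{\pm1\}^P$, and $x=(x_{p,q})_{1\le p\le q\le P}$ with $x_{p,q}\in\{\pm1\}^{d_p}$. Let $N$ be the number of labels. For each label, $G^*$ has one left and one right \emph{main vertex}. Every main vertex is joined by a \emph{pendant edge} to a private new vertex, so there are $4N$ vertices in total.

The remaining edges form sets $E_1,\dots,E_P$, which may overlap. The set $E_p$ joins the left vertex $(t,c,x)$ to the right vertex $(t',c',x')$ if
\begin{enumerate}
\itemsep=0pt
\item[(E1)] $t\le p$ and $t'\le p$;
\item[(E2)] $c'_q=-c_q$ for all $q\ge p$;
\item[(E3)] $x'_{r,q}=x_{r,q}$ for all $r\ne p$ and $q\ge r$;
\item[(E4)] $x_{p,q}$ and $x'_{p,q}$ have Hamming distance at most $d_p^{3/4}$ for all $q\ge p$.
\end{enumerate}
A main vertex has at most $P2^{P+Pd_p}$ edges in $E_p$. So it has at most $\Delta_p$ edges that are pendant or belong to $E_{p+1}\cup\dots\cup E_P$.

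\paragraph{The subgraphs $G_z$.}
Let $z=(z_1,\dots,z_P)$ with $z_p\in\{\pm1\}^{d_p}$. Given $z$, a main vertex $(t,c,x)$ has the \emph{steps}
\[
s_q=c_q\prod_{p\le q}\sgn\langle x_{p,q},z_p\rangle\qquad(q\in[P]).
\]
Its walk starts at $k$, takes the steps $s_t,s_{t+1},\dots,s_P$, and stays put once it reaches $0$ or $K$. For $p\ge t$, its \emph{height before stage $p$} is its position after the steps $s_t,\dots,s_{p-1}$. This height depends on $z$ only through $z_1,\dots,z_{p-1}$. The vertex is \emph{ruined} if its walk reaches $0$. Let $C_z$ be the set of main vertices that are not ruined.

An edge of $E_p$ is \emph{present at stage $p$} if the heights of its endpoints before stage $p$ sum to at least $K$. The spanning subgraph $G_z$ consists of all edges that are present at some stage, together with the pendant edges at $C_z$.

Finally, an edge of $E_p$ is \emph{split by $z_p$} if $\sgn\langle x_{p,q},z_p\rangle\ne\sgn\langle x'_{p,q},z_p\rangle$ for some $q\ge p$. By (E4), Lemma~\ref{lem:majority}, and~\eqref{eq:params}, every fixed $e\in E_p$ satisfies
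\begin{equation}\label{eq:rare}
\Pr_{z_p}[e\text{ is split by }z_p]\le\sqrt2\,Pd_p^{-1/8}\le\lambda_p^2 .
\end{equation}

\subsection{Matchings and Covers}

We show that $C_z$ covers all edges of $G_z$ except split ones, although $\nu(G_z)$ is almost $2|C_z|$.

\begin{lemma}\label{lem:cover}
If an edge is present at stage $p$ and is not split by $z_p$, then it has an endpoint in $C_z$.
\end{lemma}
\begin{proof}
By (E2), (E3), and the absence of a split, the steps of the two endpoints satisfy $s'_q=-s_q$ for all $q\ge p$. Their heights before stage $p$ sum to at least $K$. By (E1), this sum is unchanged from then on, up to and including the first moment at which one of the walks is at $0$ or $K$. If one walk is at $0$ at that moment, the other is at $K$. So either some walk stops at $K$ or neither walk stops. In both cases an endpoint is not ruined.
\end{proof}

\begin{lemma}\label{lem:large}
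For every $z$, we have $|C_z|\le(\frac23+\frac{10}k)N$ and $\nu(G_z)\ge(\frac43-\frac6k)N$.
\end{lemma}
\begin{proof}
The \emph{type} of a main vertex is the pair $(t,s)$, where $s\in\{\pm1\}^P$ is its vector of steps. Given $x$, the vectors $c$ and $s$ determine each other. So all types have the same size on each side, and $x$ is uniformly distributed within each type. In particular, each side has at most $(1-a)N\le2N/3$ ruined vertices, and hence $|C_z|\ge2N/3$.

\emph{Bijections between types.} Fix $p$. There is an involution $\iota$ of $\{\pm1\}^{d_p}$ such that $\langle\iota(y),z_p\rangle=-\langle y,z_p\rangle$ and the Hamming distance from $y$ to $\iota(y)$ is $|\langle y,z_p\rangle|$. Indeed, for odd $m\in[d_p]$, the pairs at distance $m$ between the levels $\langle y,z_p\rangle=m$ and $\langle y,z_p\rangle=-m$ form a regular bipartite graph of positive degree, which has a perfect matching.

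Let $(t,s)$ and $(t',s')$ be types with $t,t'\le p$. Map a left vertex $(t,c,x)$ of the first type to the right vertex $(t',c',x')$ obtained by the following changes:
\begin{itemize}
\itemsep=0pt
\item for $q<p$, let $c'_q=c_qs_qs'_q$;
\item for $q\ge p$, let $c'_q=-c_q$, and replace $x_{p,q}$ with $\iota(x_{p,q})$ if $s'_q=s_q$.
\end{itemize}
This is a bijection onto the right vertices of type $(t',s')$, and all its pairs satisfy (E1)--(E3). By Chebyshev's inequality, a uniform $y$ has $|\langle y,z_p\rangle|>d_p^{3/4}$ with probability at most $d_p^{-1/2}$. So all but a fraction $Pd_p^{-1/2}\le1/k$ of the pairs satisfy (E4) and are edges of $E_p$.

\emph{A fractional matching.} For a ruin sequence $\omega$, let $i(\omega)\ge0$ be the number of steps after which it first attains its peak. For $(\omega,\omega')$ in the support of $\mu$ and $p\in[P]$, put $t=p-i(\omega)$ and $t'=p-i(\omega')$. Call $(\omega,\omega',p)$ \emph{valid} if both $\{t,\dots,t+|\omega|-1\}$ and $\{t',\dots,t'+|\omega'|-1\}$ are contained in $[P]$. For each pair $(\omega,\omega')$, at least $P-|\omega|-|\omega'|$ values of $p$ are valid.

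For each valid triple, distribute a mass of $N\mu(\omega,\omega')/P$ over pairs of main vertices according to the following experiment. Choose $s$ uniformly subject to $(s_t,\dots,s_{t+|\omega|-1})=\omega$, and choose $s'$ in the same way for $t'$ and $\omega'$. Then choose a uniform pair of the bijection from type $(t,s)$ to type $(t',s')$. By~\eqref{eq:duration}, the total mass is at least
\[
N\Bigl(1-a-\frac{4k^2}P\Bigr)\ge\Bigl(\frac23-\frac5k\Bigr)N .
\]

Only ruined vertices receive mass. For $t+|\omega|-1\le P$, consider the $N2^{-|\omega|}/P$ left vertices that have first coordinate $t$ and are ruined along $\omega$. They receive mass only from the triples $(\omega,\cdot,t+i(\omega))$. This mass is at most $N2^{-|\omega|}/P$ in total, and it is spread uniformly over them. The same holds on the right, so every vertex has load at most $1$. Consequently each side has at least $(\frac23-\frac5k)N$ ruined vertices, which proves the bound on $|C_z|$.

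In the experiment for $(\omega,\omega',p)$, the heights of the two vertices before stage $p$ are the peaks of $\omega$ and $\omega'$. They sum to at least $K$ by Lemma~\ref{lem:pairing}. Hence the chosen pair is an edge of $G_z$ whenever it lies in $E_p$, which happens with probability at least $1-1/k$. Discarding the other pairs leaves a fractional matching of value at least $(\frac23-\frac6k)N$ on the ruined vertices. By Theorem~\ref{thm:edmonds}, they span a matching at least this large. Adding the $|C_z|\ge2N/3$ pendant edges completes the proof.
\end{proof}

\subsection{Stable Algorithms Miss the Split Edges}

\begin{lemma}\label{lem:miss}
Suppose that each $z$ is assigned a fractional matching $f(z)\in\mathbb{R}_{\ge0}^{E(G^*)}$ supported on $G_z$, and that
\begin{equation}\label{eq:stable}
\|f(z)-f(z')\|_1\le L\,|G_z\triangle G_{z'}|\qquad\text{for all }z,z'.
\end{equation}
Then, for uniformly random $z$, we have $\E\|f(z)\|_1\le(\frac23+\frac{12}k)N$.
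\end{lemma}
\begin{proof}
Let $Y_p=\sum_{e\in E_p}f_e(z)\,\mathbf 1[e\text{ is split by }z_p]$. The set $C_z$ covers the pendant edges of $G_z$, so Lemma~\ref{lem:cover} gives $\|f(z)\|_1\le|C_z|+\sum_pY_p$. By Lemma~\ref{lem:large}, it suffices to prove $\E Y_p\le2N/(kP)$ for each $p$.

Obtain $z'$ from $z$ by flipping each coordinate of $z_p$ independently with probability $\gamma_p$. Presence at the stages $1,\dots,p$ does not depend on $z_p$. So every edge of $G_z\triangle G_{z'}$ is pendant or lies in $E_{p+1}\cup\dots\cup E_P$, and it has a main endpoint whose vector of steps has changed.

To count such endpoints, apply Lemma~\ref{lem:majority} with the roles of $x$ and $z$ exchanged. If $r$ coordinates are flipped, the steps change for at most a fraction $P\sqrt{2r/d_p}$ of the $2N$ main vertices. Since $\E r=\gamma_pd_p$, Jensen's inequality and~\eqref{eq:params} give
\begin{equation}\label{eq:few-changes}
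\E\|f(z)-f(z')\|_1\le L\cdot\Delta_p\cdot2NP\sqrt{2\gamma_p}\le\frac N{2kP}.
\end{equation}

Now fix all hidden vectors except $z_p$. By~\eqref{eq:rare}, Lemma~\ref{lem:hiding} applies to the function $z_p\mapsto f_e(z)$ and the event that $e$ is split by $z_p$, for each $e\in E_p$. Sum over $e$ and average over the other hidden vectors. Using $\sum_{e\in E_p}f_e(z)\le N$ and~\eqref{eq:few-changes}, we obtain
\[
\E Y_p\le\lambda_pN+2\E\|f(z)-f(z')\|_1\le\frac{2N}{kP}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For (i), suppose that $\A$ has sensitivity at most $L$ on all spanning subgraphs of $G^*$, and let $f_e(z)=\Pr[e\in\A(G_z)]$. Under any coupling, the expected symmetric difference of two random sets is at least the $\ell_1$ distance between their vectors of marginals. Passing from $G_z$ to $G_{z'}$ one edge at a time therefore proves~\eqref{eq:stable}.

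For (ii), suppose that $\A$ is $L$-Lipschitz on $G^*$. Let $w_z$ be the indicator vector of the edges of $G_z$, and let $f_e(z)=w_z(e)\Pr[e\in\A(G^*,w_z)]$. For such weights, $d_{\mathrm w}$ is the size of the symmetric difference of the weight-one parts of the outputs. Hence~\eqref{eq:stable} holds again.

In both cases, $\|f(z)\|_1$ is the expected value of the output and $\nu(G_z)$ is the optimum. Since $k\ge32$, we have $\nu(G_z)\ge N$. By Lemmas~\ref{lem:large} and~\ref{lem:miss}, some $z$ satisfies
\[
\|f(z)\|_1-\frac{\nu(G_z)}2\le\frac{15N}k<\epsilon\,\nu(G_z).
\]
So $\A$ is not a $(1/2+\epsilon)$-approximation algorithm.

It remains to count the vertices. Put $X_p=kL\Delta_p$. By~\eqref{eq:params}, $1/\gamma_p\le64X_p^{14}$ and $d_p\le(2P)^82^{16/\gamma_p}+2$. Thus $X_{p-1}\le\exp^{(C_0)}(X_p)$ for an absolute constant $C_0$. Since $X_P=kL$ and $N\le\Delta_0^P$, we get $4N\le\exp^{(O(P))}(L)$, where $P=O(\epsilon^{-3})$.
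\end{proof}

\appendix
\section{Missing Proofs}\label{app:missing}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $\ell=\lceil2/\eta\rceil$, $p=2^{-2\beta\ell}$, and $T=\lceil p^{-1}\ln(2/\eta)\rceil$. Start with $M=\emptyset$ and repeat the following $T$ times. Select each edge independently with probability $1/2$, using a fresh coin attached to its pair of endpoints. Then augment $M$ along every connected component of the selected edges that is an augmenting path with fewer than $2\ell$ edges.

Let $M^*$ be a maximum matching, and let $\nu=|M^*|$. The set $M\triangle M^*$ contains at least $\nu-|M|$ vertex-disjoint augmenting paths. At most $\nu/\ell\le\eta\nu/2$ of them have $2\ell$ or more edges. Each of the others is a component of the selected edges with probability at least $p$. So the quantity $X=(1-\eta/2)\nu-|M|$ has conditional expectation at most $(1-p)X$ after one iteration. After $T$ iterations $\E X\le\eta\nu/2$, that is, $\E|M|\ge(1-\eta)\nu$.

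Whether an edge is in the output is determined by the graph and the coins within distance $O(T\ell)$ of it. The outputs on $H$ and $H'$ can therefore differ only on edges that are within this distance, in $H$ or in $H'$, of an endpoint of an edge of $H\triangle H'$. There are $O_{\beta,\eta}(|H\triangle H'|)$ such edges.
\end{proof}

\end{document}
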